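# Online metric matching below log² n, via shadow prices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm for online minimum-cost matching on arbitrary metrics, with adversarial arrivals, whose competitive ratio is $O((\log n\log\log n)^{3/2})$. The best previous bound, from 2007, is $O(\log^2 n)$. On metrics of polylogarithmic aspect ratio we obtain $\log n\,(\log\log n)^{O(1)}$, which is optimal up to the $\log\log n$ factors. The proof expresses the cost of each request through its shadow price in a randomly priced matching market.

## 1. Introduction

In online metric matching, $n$ servers sit at known points of a metric space. Then $n$ requests arrive one at a time. Each must be assigned immediately and irrevocably to an unused server, at a cost equal to their distance. A randomized algorithm is $\beta$-competitive if, on every fixed request sequence, its expected cost is at most $\beta\cdot\mathrm{OPT}$. Here $\mathrm{OPT}$ is the cost of the best perfect matching.

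### Previous results

The optimal deterministic ratio is $2n-1$, attained by the Permutation algorithm [1, 2]. For randomized algorithms, Meyerson, Nanavati and Poplawski [3] proved an $O(\log^3 n)$ upper bound and an $\Omega(\log n)$ lower bound. The lower bound holds on uniform metrics. Bansal, Buchbinder, Gupta and Naor [4] improved the upper bound to $O(\log^2 n)$ in 2007. The answer has long been conjectured to be $\Theta(\log n)$; see [5].

Better bounds are known under restrictions. The ratio $O(\log n)$ is achievable on doubling metrics [6] and for random-order arrivals [7]. Constant ratios for i.i.d. arrivals were proved recently [8, 9, 10]. The last of these papers, from December 2026, still lists the adversarial gap as a major open question. To my knowledge, no $o(\log^2 n)$ bound was known for the general problem.

### New results

**Theorem 1.** On every metric space there is a randomized algorithm for online metric matching with competitive ratio $O((\log n\log\log n)^{3/2})$.

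Let $\Delta$ be the ratio of the largest to the smallest nonzero distance between servers.

**Theorem 2.** Put $\ell=\log\log n$. If $\Delta\le n^2$, there is a randomized algorithm with competitive ratio
$$O\Big(\ell\log n\,\big(\sqrt{\ell\log(2\Delta)}+\ell^5\big)\Big).$$

Theorem 1 shows that $\log^2 n$ is not the right order. Theorem 2 proves the conjecture up to $(\log\log n)^{O(1)}$ factors when $\Delta$ is polylogarithmic. **The full conjecture remains open:** on general metrics a gap of $\sqrt{\log n}\,(\log\log n)^{3/2}$ is left.

### Method and credits

Delarue and Karakolios [11], building on [12], study pricing experiments in matching markets. The value of a matching market is piecewise linear and concave. They write the global effect of an intervention as an integral of shadow prices along a path of increasing demand.

We borrow their language for a similar, telescoping decomposition along the arrival sequence. Let $u_t$ be the increase in the optimal cost caused by request $t$, that is, its shadow price. The $u_t$ sum to the optimum. We put random prices on locations and differentiate $u_t$ with respect to them. The derivative identifies the server that request $t$ ultimately consumes.

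On a tree of depth $h$, integration by parts then expresses the expected cost of the request as $2\,\mathbb E[u_tY_t]$. Here $Y_t$ is a sum of $h$ independent centered variables, so its typical size is $\sqrt h$.

This helps only if $u_t$ does not concentrate on rare prices for which $Y_t$ is large. Section 3 rules that out when servers have small total *reach*. Sections 4 and 5 convert any instance, online, into one with small total reach. Two logarithmic losses occur in the conversion: embedding into a tree, and searching for the right server. In [4] these losses multiply. Here they add, up to a factor $\log\log n$.

Several ingredients adapt earlier ideas:

- Maintaining an optimal matching is the Permutation algorithm [1, 2].
- Random prices come from follow-the-perturbed-leader [13].
- The integration by parts is that of the Steiner point method [14, 15].
- The random tree is that of [16, 17].
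- Lemma 5 is a weighted version of the expansion argument of Bernstein, Holm and Rotenberg [18].
- The radii in Section 4 are those of priority sampling [19].

The only results on online matching used without proof are the $O(\log^2 n)$ ratio of [4] and the deterministic $2n-1$ ratio of [1, 2]. Both hold on every metric.

### Conventions

We assume $n\ge16$. As in [3], move each request to its nearest server location. The total displacement is at most $\mathrm{OPT}$, so a ratio $\beta$ for the moved requests gives a ratio $2\beta+1$ for the original ones. We may therefore assume that all requests lie in the set $P$ of server locations, where $|P|\le n$.

In Sections 2–5, nonzero distances in $P$ lie in $[1,\Delta]$ with $\Delta\le n^2$. We write $B(x,L)$ for the closed ball in $(P,d)$, and put $h=\lceil\log_2\Delta\rceil+1$.

## 2. A random tree, and searching in it

For $k=0,\dots,h-1$, independently choose $R_k$ uniformly in $[2^{k-2},2^{k-1}]$ and a uniformly random order of $P$. Assign each point to the first point of the order within distance $R_k$. This gives a partition $\mathcal Q_k$ whose parts have diameter at most $2^k$. The parts of $\mathcal Q_0$ are singletons.

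The level-$k$ nodes of the tree $T$ are the parts of the common refinement of $\mathcal Q_k,\dots,\mathcal Q_{h-1}$. The root, at level $h$, is $P$. The edge above a level-$k$ node has length $2^k$.

Two distinct points with lowest common ancestor at level $k$ have tree distance $2(2^k-1)\ge2^k$. Hence $d_T\ge d$.

Let $v_k(x)$ be the level-$k$ node containing $x$. For nonempty $B\subseteq P$, let $n_k(B)$ be the number of level-$k$ nodes meeting $B$, and define
$$X(B)=1+\sum_{k<h}2^k\ln n_k(B).$$
Then
$$\operatorname{diam}_T B\le 2\sum_{k:\,n_k(B)\ge2}2^k\le 3X(B).$$

**Lemma 3.** For $x\in P$ and $L\ge1$, we have $\mathbb E\,X(B(x,L))=O(L\log n)$. In particular, $\mathbb E\,d_T(x,y)=O(d(x,y)\log n)$.

*Proof.* Let $q_i$ be the number of parts of $\mathcal Q_i$ meeting $B=B(x,L)$. Since $n_k(B)\le\prod_{i\ge k}q_i$,
$$X(B)\le 1+2\sum_i2^i\ln q_i .$$
The indices with $2^i\le8L$ contribute at most $16L\ln n$ to the last sum.

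Suppose $2^i>8L$. Condition on $R_i=R$ and write $b(y)=|B(x,y)|$. A center that receives a point of $B$ lies in $B(x,R+L)$ and is not preceded by any point of $B(x,R-L)$. Therefore
$$\mathbb E[q_i\mid R]\le1+\frac{b(R+L)-b(R-L)}{b(R-L)+1}\le\frac{b(R+L)}{b(R-L)}.$$
The ranges of the $R_i$ have disjoint interiors. By Jensen's inequality,
$$\sum_{i:\,2^i>8L}2^i\,\mathbb E\ln q_i\le4\int_L^\infty\big(\ln b(R+L)-\ln b(R-L)\big)\,dR\le8L\ln n.$$
For the last assertion, take $L=d(x,y)$ when $x\ne y$. ∎

**Lemma 4 (search).** Fix $T$ and a nonempty $B\subseteq P$. There is a random ranking of the servers located in $B$ with the following property. Let $A_1\supseteq\dots\supseteq A_q$ be any fixed nonempty sets of these servers, and let $s_i$ be the top-ranked server of $A_i$. Then
$$\mathbb E\,\#\{i:s_i\ne s_{i+1}\}\le2\ln n,\qquad \mathbb E\sum_id_T(s_i,s_{i+1})=O(X(B)\log\log n).$$

*Proof.* Put $X=X(B)$, $\lambda=X/\ln n$, and $I=\{k:2^k>\lambda,\ n_k(B)\ge2\}$. Every $k\in I$ has $\lambda<2^k\le X/\ln2$. Thus $|I|=O(\log\log n)$.

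Give each server $s$ and each node $v$ independent mean-one exponential variables $E_s$ and $E_v$. Rank the servers by decreasing value of
$$\varphi(s)=\lambda E_s+\sum_{k\in I}2^kE_{v_k(s)}.$$
The expected maximum of $m$ such exponentials is at most $1+\ln m$. Also, $\varphi(s_q)$ is at least the score of any fixed member of $A_q$. Hence
$$\mathbb E[\varphi(s_1)-\varphi(s_q)]\le\lambda\ln n+\sum_{k\in I}2^k\ln n_k(B)\le2X.\tag{1}$$

Consider either the partition into single servers, with $D=\lambda$, or the partition into level-$k$ nodes for some $k\in I$, with $D=2^k$. We claim that
$$D\cdot\Pr[s_i,s_{i+1}\text{ lie in different parts}]\le\mathbb E[\varphi(s_i)-\varphi(s_{i+1})].\tag{2}$$

Fix a part $v$ meeting $A_i$, and condition on all variables except $E_v$. If $A_i\subseteq v$, no change of part is possible. Otherwise, define
$$G=\max_{A_i\cap v}\varphi-\max_{A_i\setminus v}\varphi,\qquad g=\max_{A_i\cap v}\varphi-\max_{A_{i+1}\cap v}\varphi\in[0,\infty].$$
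The number $g$ does not depend on $E_v$. Almost surely, $s_i\in v$ if and only if $G>0$. On this event, $\varphi(s_i)-\varphi(s_{i+1})\ge\min(g,G)$, and $s_{i+1}\notin v$ implies $G\le g$.

Given $G>0$, memorylessness shows that $G$ is a nonnegative constant plus an exponential of mean $D$. So
$$\mathbb E[\min(g,G)\mid G>0]\ge D(1-e^{-g/D})\ge D\Pr[G\le g\mid G>0].$$
Multiplying by $\Pr[G>0]$, removing the conditioning and summing over $v$ proves (2).

By (1) and (2), the expected number of changes of part is at most $2X/D$. Taking $D=\lambda$ gives the first bound. For the second, use
$$d_T(s,s')\le4\lambda\,\mathbf 1[s\ne s']+\sum_{k\in I}2^{k+1}\,\mathbf 1[v_k(s)\ne v_k(s')].$$
The expected total length is at most $8X+4X|I|$. ∎

## 3. Matching with small total reach

Fix the tree $T$. A *reach instance* is a finite online sequence of arrivals at leaves of $T$. Each arrival is either a request or a server $s$ with an integer *reach* $w_s\ge0$.

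A request $r$ is *adjacent* to a server $s$ if $s$ arrived before $r$ and $d_T(r,s)\le w_s$. The instance is *feasible* if some matching in this graph covers all requests. We use three parameters:

- $Z$, the least $d_T$-cost of such a matching;
- $W=\sum_sw_s$, the total reach;
- $N$, the number of servers.

An online algorithm must assign each request to an unused server that has already arrived. **It need not use an adjacent server.** Adjacency restricts only the benchmark $Z$.

Let $r_1,r_2,\dots$ be the requests of a feasible instance. The *weight* of an alternating path is the sum of the reaches of its servers. Define $a_t$ as the maximum, over all matchings of $r_1,\dots,r_{t-1}$ to adjacent servers, of the least weight of an augmenting path from $r_t$.

**Lemma 5.** $\sum_ta_t=O\big(W\log^2(N+W+2)\big)$.

*Proof.* Fix $\varepsilon>0$ and give server $s$ the capacity $b_s=\max(0,1-\varepsilon w_s)$. Write $\Gamma$ for the neighborhood of a set of requests, and put
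$$D_t=\max_{J\subseteq\{r_1,\dots,r_t\}}\Big(|J|-\sum_{s\in\Gamma(J)}b_s\Big).$$
This sequence is nondecreasing and starts at $D_0=0$. Hall's condition gives $D_t\le\varepsilon W$. So at most $2\varepsilon W$ indices have $D_t-D_{t-1}\ge1/2$.

We claim that every other index satisfies
$$a_t\le\kappa/\varepsilon,\qquad\text{where }\kappa=1+\ln(2N+1).\tag{3}$$

Fix such a $t$, a matching $\mu$ of the earlier requests, and a set $J_0$ attaining $D_{t-1}$. Call a server $s$ *usable* if $s\notin\Gamma(J_0)$ and $w_s<1/\varepsilon$.

For usable $s$, consider the alternating paths from $r_t$ to $s$ that contain only usable servers. Let $\alpha(s)$ be their least weight, not counting $w_s$. Put $\alpha(s)=\infty$ if there is no such path.

Let $y^*=\ln(2N+1)/\varepsilon$. If some unmatched usable server has $\alpha(s)\le y^*$, there is an augmenting path of weight at most $\kappa/\varepsilon$. Suppose there is no such server.

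For $0\le y\le y^*$, define the following sets of usable servers, all of which are matched:
$$U=\{s:\alpha(s)\le y\},\qquad U'=\{s:\alpha(s)+w_s\le y\}.$$
Let $J$ consist of $r_t$ and the requests that $\mu$ matches to $U'$. The set $J$ is disjoint from $J_0$, because $U'$ avoids $\Gamma(J_0)$. Every usable neighbor of $J$ is in $U$. Every other neighbor outside $\Gamma(J_0)$ has capacity zero. Testing $J_0\cup J$ in the definition of $D_t$ gives
$$\tfrac12>D_t-D_{t-1}\ge1+|U'|-|U|+\varepsilon\sum_{s\in U}w_s.\tag{4}$$

Now let
$$H(y)=\sum_{s\text{ usable}}\min\big(w_s,(y-\alpha(s))_+\big).$$
This function is continuous and piecewise linear, with right derivative $|U|-|U'|$. Also $H(y)\le\sum_{s\in U}w_s$. By (4), $H'\ge\frac12+\varepsilon H$ on $[0,y^*]$. Hence
$$H(y^*)\ge\frac{e^{\varepsilon y^*}-1}{2\varepsilon}=\frac N\varepsilon.$$
But every usable server has $w_s<1/\varepsilon$, so $H(y^*)<N/\varepsilon$. This contradiction proves (3).

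Taking $\varepsilon=2\kappa/j$ gives $\#\{t:a_t\ge j\}\le4\kappa W/j$. Each $a_t$ is an integer at most $W$. Summing over $j=1,\dots,W$ finishes the proof. ∎

**Proposition 6.** There is a randomized online algorithm with the following guarantee. On every fixed feasible reach instance, and for every $p\ge2$, its expected $d_T$-cost is at most
$$O\big(\sqrt{ph}+p^5\big)\cdot Z^{1-1/p}\,\big(W\log^2(N+W+2)\big)^{1/p}.$$

*Proof.* **The algorithm.** For each non-root node $v$, independently draw $\xi_v\in(-1,1)$ with density $f(x)\propto e^{-1/(1-x^2)}$. Define location prices and perturbed costs by
$$\theta(x)=\sum_{k<h}2^k\xi_{v_k(x)},\qquad c(r,s)=d_T(r,s)+\theta(s)-\theta(r).$$
Common ancestors cancel in $\theta(s)-\theta(r)$, so $0\le c(r,s)\le2d_T(r,s)$.

Let $V_t(\xi)$ be the least $c$-cost of matching $r_1,\dots,r_t$ to adjacent servers. Maintain an optimal matching $\mu_t$, obtained from $\mu_{t-1}$ by one augmenting path.

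This is possible for the usual reason. New servers are not adjacent to old requests, so $\mu_{t-1}$ remains optimal for the old requests. Consider its symmetric difference with any optimum for time $t$. Each component not containing $r_t$ can be flipped in either matching, so it has zero net cost. The component containing $r_t$ is the required path.

Thus $\mu_t$ uses the servers of $\mu_{t-1}$ and one new server $s_t$. The algorithm assigns $r_t$ to $s_t$.

**Shadow prices.** Let $u_t=V_t-V_{t-1}$. Then
$$0\le u_t\le2a_t\ \text{ for every }\xi,\qquad\sum_t\mathbb E\,u_t\le Z.\tag{5}$$
The lower bound holds because $c\ge0$. For the upper bound, augment $\mu_{t-1}$ along a path of weight at most $a_t$. Each server $s$ on the path gains one edge, of cost at most $2w_s$. The last inequality follows by telescoping, since $\mathbb E\,c=d_T$.

The function $V_t$ is a minimum of finitely many affine functions of $\xi$. At almost every $\xi$, its gradient is therefore the gradient of the cost of $\mu_t$. So for a level-$k$ node $v$,
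$$\frac{\partial u_t}{\partial\xi_v}=2^k\big(\mathbf 1[s_t\in v]-\mathbf 1[r_t\in v]\big).$$
Summing over the non-root nodes that contain $r_t$ gives
$$d_T(r_t,s_t)=-2\sum_{k<h}\frac{\partial u_t}{\partial\xi_{v_k(r_t)}}.$$

The function $u_t$ is Lipschitz, and $f$ vanishes at $\pm1$. With $\psi=f'/f$, integration by parts yields
$$\mathbb E\,d_T(r_t,s_t)=2\,\mathbb E[u_tY_t],\qquad Y_t=\sum_{k<h}\psi(\xi_{v_k(r_t)}).\tag{6}$$

All the $Y_t$ have the same law. Apply Hölder's inequality jointly over $t$ and $\xi$, and then use (5):
$$\sum_t\mathbb E[u_t|Y_t|]\le\Big(\sum_t\mathbb E\,u_t\Big)^{1-1/p}\Big(\sum_t\mathbb E[u_t|Y_t|^p]\Big)^{1/p}\le Z^{1-1/p}\Big(2\sum_ta_t\Big)^{1/p}\|Y_1\|_p.$$
The last step uses that $a_t$ does not depend on $\xi$. By Lemma 5, it remains to show that $\|Y_1\|_p=O(\sqrt{ph}+p^5)$.

**The moment bound.** Write $Y_1=\psi_1+\dots+\psi_h$. The summands are independent and symmetric. For $\xi$ with density $f$, let $Q=1/(1-\xi^2)$. Then $|\psi(\xi)|\le2Q^2$ and $\mathbb E\,e^Q<\infty$. Hence $\|\psi_1^2\|_p=O(p^4)$.

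For independent symmetric variables $\zeta_i$, Khintchine's inequality gives
$$\Big\|\sum_i\zeta_i\Big\|_p^2\le p\,\Big\|\sum_i\zeta_i^2\Big\|_{p/2}.\tag{7}$$
Apply (7) to $\zeta_i=\psi_i^2-\tilde\psi_i^2$, where the $\tilde\psi_i$ are independent copies. With Jensen's and Minkowski's inequalities, this gives
$$\Big\|\sum_i\psi_i^2\Big\|_p\le h\,\mathbb E\psi_1^2+2\sqrt{ph}\,\|\psi_1^2\|_p=O(h+p^9).$$
Applying (7) to $\zeta_i=\psi_i$ now gives $\|Y_1\|_p^2=O(ph+p^{10})$. ∎

## 4. Predicting the edge lengths of a good matching

We return to the original instance, with requests $r_1,\dots,r_n$. Simulate the algorithm of [4] on it. Let $m_t$ be the server that the simulation assigns to $r_t$. Put $\delta_t=d(r_t,m_t)$ and $A=\sum_t\delta_t$, so that $\mathbb E\,A=O(\log^2 n)\,\mathrm{OPT}$.

When $r_t$ arrives, draw an independent uniform $U_t\in(0,1)$ and define its *radius*
$$\rho_t=\min\Big(\Delta,\ \frac{6\,\delta_t\ln n}{U_t}\Big).$$
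Then $\rho_t\ge\delta_t$, and $\rho_t$ is either $0$ or at least $1$. Integrating over $U_t$ gives $\mathbb E[\rho_t\mid\delta_t]\le6\delta_t\ln n\,(1+\ln\Delta)$. Therefore
$$\mathbb E\sum_t\rho_t=O(\log^4 n)\,\mathrm{OPT}.\tag{8}$$

**Lemma 7.** There is a permutation $\pi$ of $\{1,\dots,n\}$, determined by the input, the simulation and the radii, such that
$$d(r_t,m_{\pi(t)})\le\min(\rho_t,\rho_{\pi(t)})\quad\text{for all }t,\tag{9}$$
and $\mathbb E\sum_td(r_t,m_{\pi(t)})=O(\mathrm{OPT})$.

The permutation $\pi$ is used only in the analysis.

*Proof.* Condition on the simulation. Choose a permutation $\sigma$ with $\sum_td(r_t,m_{\sigma(t)})=\mathrm{OPT}$. An *arc* is a nonempty set of consecutive elements of a cycle of $\sigma$. There are at most $n^2$ arcs. Write $\delta(I)=\sum_{i\in I}\delta_i$.

Call the radii *good* if every arc $I$ contains an $i$ with $\rho_i\ge\min(\Delta,2\delta(I))$. An arc with $\delta(I)=0$ cannot fail this condition. Any other arc fails with probability at most
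$$\prod_{i\in I}\Big(1-\frac{3\delta_i\ln n}{\delta(I)}\Big)_+\le n^{-3}.$$
So the radii are good with probability at least $1-1/n$. If they are not good, let $\pi$ be the identity. It satisfies (9) and has cost $A$.

Suppose the radii are good. Start with $\pi=\sigma$. While some $t$ violates (9), take whichever of $t$ and $\pi(t)$ has the smaller radius, splice it out of its cycle, and make it a fixed point. Call that element *deleted*. Fixed points satisfy (9). So the process ends, and each cycle of $\sigma$ keeps an undeleted element.

For undeleted $t$, let $I_t$ be the set of deleted elements between $t$ and $\pi(t)$ along the cycle of $\sigma$. Put
$$z_t=\sum_{i\in\{t\}\cup I_t}d(r_i,m_{\sigma(i)}).$$
The $z_t$ sum to $\mathrm{OPT}$. The triangle inequality gives $d(r_t,m_{\pi(t)})\le z_t+\delta(I_t)$. We maintain two invariants:

1. $\rho_i<\min(\Delta,2z_t)$ for every $i\in I_t$.
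2. $\delta(I_t)\le z_t$.

Both hold initially. Suppose $x$ is deleted because $t$ violates (9). By invariant 2,
$$\rho_x<d(r_t,m_{\pi(t)})\le\min(\Delta,2z_t).$$
The deletion merges the two links at $x$. The merged link has an arc $I$ of deleted elements, and its value $z$ is the sum of the two old values. So invariant 1 is preserved. By goodness, some $i\in I$ satisfies
$$\min(\Delta,2\delta(I))\le\rho_i<\min(\Delta,2z).$$
This forces $\delta(I)<z$, so invariant 2 is preserved.

At the end, the undeleted elements cost at most $2\,\mathrm{OPT}$ and the deleted ones cost at most $\mathrm{OPT}$. The overall expected cost is at most $3\,\mathrm{OPT}+\mathbb E\,A/n=O(\mathrm{OPT})$. ∎

## 5. Proof of Theorem 2

Draw $T$ independently of the simulation and the radii. We build a reach instance online and run Proposition 6 on it, using fresh randomness. Set
$$\eta=\lceil\ln n\rceil^{-2},\qquad K=2h/\eta=O(\log^3 n).$$

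### 5.1 Scouts

*Step $t$* is the processing of request $r_t$. Let $F_t$ be the set of servers other than $m_1,\dots,m_t$.

At step $t$, for every integer $j\ge0$ with $2^j<2\rho_t$, create $K$ *scouts of class $j$* with region $B(r_t,2^j)$. There are at most $h$ classes. Each scout draws an independent ranking of the servers in its region, as in Lemma 4.

At every step $t$, the scouts within each class choose in order of creation. A server is *available* to a scout if it is in $F_t$, lies in the scout's region, and has not been chosen at this step by an earlier scout of the same class. The scout *occupies* its top-ranked available server, if there is one. Different classes do not interact.

We need two facts.

**(S1)** *A scout's available set shrinks over time and does not depend on its own ranking.*

Let $F_t^i$ be what remains of $F_t$ after the first $i$ scouts of the class have chosen. Consider scouts that exist at step $t-1$, and suppose $F_t^{i-1}\subseteq F_{t-1}^{i-1}$. The previous choice of scout $i$ is then either absent from $F_t^{i-1}$ or chosen again. So $F_t^i\subseteq F_{t-1}^i$, and induction on $i$ shows that the sets shrink. They involve only the rankings of earlier scouts. Thus Lemma 4 applies to each scout, conditionally on $T$, the simulation, the radii and the earlier rankings.

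**(S2)** *If no class-$j$ scout occupies $m_t$ at step $t-1$, then no existing class-$j$ scout moves at step $t$.*

This also follows by induction along the order of creation, since only an unchosen server was removed.

A *stay* is a maximal run of steps during which one scout occupies one server. Every stay ends, because $F_n$ is empty.

### 5.2 The reach instance

A *relay at $x$ with reach $w$* is a new server at $x$ with reach $w$, followed immediately by a new request at $x$. A relay of *range $L$* is one with reach $\operatorname{diam}_TB(x,L)$. Its server is adjacent to every later request in $B(x,L)$.

The reach instance begins with the $n$ real servers, each with reach $0$. Step $t$ appends the following, in this order.

- **(a)** For each stay that begins at this step, on a server $s$ and in class $j$: a *loan relay* at $s$ of range $2^{j+1}$.
- **(b)** For each scout that leaves a server $s$ at this step: a *return relay* at $s$ with reach $0$.
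- **(c)** The *main relay* of $m_t$, located at $m_t$, of range $4\rho_t$.
- **(d)** The real request $r_t$.

**Lemma 8.** An online solution of the reach instance yields an online solution of the original instance whose $d$-cost is at most the $d_T$-cost of the former.

*Proof.* Between relays, maintain a bijection $\phi$ from the unused servers of the reach instance to the unused real servers. Initially it is the identity. Let $\Psi=\sum_yd(y,\phi(y))$.

Suppose the request of a relay at $x$ is assigned to $y$. If $y$ is that relay's own server, change nothing. Otherwise, the relay's server inherits the partner $\phi(y)$, and $\Psi$ grows by at most $d(x,y)$.

If a real request $r$ is assigned to $y$, serve it by $\phi(y)$ and delete the pair. This costs at most $d(r,y)$ plus the decrease in $\Psi$.

The claim follows because $\Psi$ starts at $0$, stays nonnegative, and $d\le d_T$. ∎

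**Lemma 9.** Always $N,W\le n^{O(1)}$. Moreover, $\mathbb E\,W=O(\log^9 n)\,\mathrm{OPT}$.

*Proof.* There are at most $nhK$ scouts, each with at most $n$ stays. Every reach is at most $2^{h+1}$. This proves the first claim.

Condition on the simulation and the radii. By Lemma 3, the main relay of $m_t$ has expected reach $O(\rho_t\log n)$.

Consider a class-$j$ scout created at step $t$. Given $T$, it has at most $1+2\ln n$ stays in expectation, by (S1) and Lemma 4. Each of its loan relays has reach at most $\operatorname{diam}_TB(r_t,3\cdot2^j)$. By Lemma 3, the scout contributes $O(2^j\log^2 n)$ in expectation.

Step $t$ therefore accounts for $O(K\rho_t\log^2 n)$ in total. Now apply (8). ∎

### 5.3 The reach instance has a cheap matching

**Lemma 10.** The reach instance is always feasible, and $\mathbb E\,Z=O(\log n\log\log n)\,\mathrm{OPT}$.

*Proof.* We construct a flow. Each real server supplies one unit. Flow moves from a server to an adjacent request. Flow that enters the request of a relay leaves from the server of that relay. We arrange that every real request receives one unit and every relay carries at most one unit.

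Such a flow suffices. If a relay carries $f$ units, match its request to its own server with weight $1-f$, at no cost. The result is a fractional matching that covers all requests. By integrality of bipartite matching, the instance is feasible and $Z$ is at most the cost of the flow.

Split the unit of each real server into a *reserve* of $\eta$ and a *bulk* of $1-\eta$. A *piece* is $(1-\eta)/K$ units, which is at most $\eta/(2h)$.

**Reserves.** Below we mark certain stays as *used*. For each used stay on a server $s$, one piece of the reserve of $s$ enters the stay's loan relay. One piece from elsewhere later enters the stay's return relay and rejoins the reserve of $s$. A reserve is thus held by the real server and its return relays. It can reach later relays at that location at no cost.

At any moment, at most two pieces per class are on loan from $s$: one for the occupant at the previous step and one for the occupant at the current step. These total at most $\eta$, so the reserve is never overdrawn.

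Since (b) precedes (c), every loan from $m_t$ is returned before the main relay of $m_t$. The whole reserve of $m_t$ then passes through that relay to $r_t$. This edge exists because $\delta_t\le\rho_t$.

**Bulks.** Take $\pi$ from Lemma 7. Fix $t$ and put $s=m_{\pi(t)}$. We use the bulk of $s$ to deliver the remaining $1-\eta$ units to $r_t$.

*Case 1: $d(r_t,s)=0$.* Send the bulk directly.

*Case 2: $d(r_t,s)>0$ and $\pi(t)\le t$.* Send the bulk through the main relay of $s$. This relay precedes $r_t$ and is adjacent to it, by (9).

*Case 3: $d(r_t,s)>0$ and $\pi(t)>t$.* Put $j=\lceil\log_2d(r_t,s)\rceil$ and $B=B(r_t,2^j)$. By (9),
$$2^j<2\min(\rho_t,\rho_{\pi(t)}).$$
So step $t$ creates $K$ scouts of class $j$ with region $B$, and $s$ lies in $B$.

Let $e$ be the first relay that is either a class-$j$ loan relay on $s$ or the main relay of $s$. Let $\tau\le\pi(t)$ be its step. The range of $e$ is at least $2^{j+1}$, so $e$ is adjacent to every later request in $B$. The same holds for every loan relay of the $K$ scouts.

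Send the bulk of $s$ into $e$. If $\tau\le t$, forward it to $r_t$.

Suppose instead that $\tau>t$. During steps $t,\dots,\tau-1$, the simulation has not taken $s$ and no class-$j$ scout occupies it. So $s$ is available to each of the $K$ scouts, and each of them occupies some server throughout these steps.

For each of these scouts, let $s_1,\dots,s_q$ be the servers that it successively occupies during those steps. Mark these stays as used. Route one piece along each of the following edges:

- from the loan relay of $s_1$ to $r_t$;
- from the loan relay of $s_{i+1}$ to the return relay of $s_i$, for $i<q$;
- from $e$ to the return relay of $s_q$.

Edges of the first two kinds go forward in time, because (a) precedes (b) and (d).

For the last edge, the return relay of $s_q$ occurs at step $\tau$ or later. If $e$ is a loan relay, it precedes that return relay. If $e$ is the main relay of $s$, then by (S2) the scout does not move at step $\tau$. Its return relay then occurs at a strictly later step. So this edge also goes forward in time.

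Each used stay gets its piece back. In total, the $K$ scouts deliver $1-\eta$ units to $r_t$ and draw $1-\eta$ units from $e$.

**Capacities.** Each bulk serves one request. Each scout works only for the request that created it. A main relay carries at most one reserve and one bulk. A loan relay carries at most one piece and one bulk. A return relay carries at most one piece. Every load is therefore at most $1$.

**Cost.** Condition on the simulation and the radii. This fixes $\pi$, and $T$ is independent of them.

The reserves cost $\eta\sum_td_T(r_t,m_t)$. By Lemma 3, its expectation is $O(\eta A\log n)$.

In Case 2, the cost is at most $d_T(r_t,s)$.

In Case 3, the cost is at most $2\operatorname{diam}_TB$ plus the average, over the $K$ scouts, of the total tree distance that a scout travels. By (S1) and Lemma 4, its expectation given $T$ is $O(X(B)\log\log n)$. By Lemma 3, averaging over $T$ gives $O(d(r_t,s)\log n\log\log n)$.

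Removing the conditioning,
$$\mathbb E\,Z=O(\eta\log n)\,\mathbb E\,A+O(\log n\log\log n)\,\mathbb E\sum_td(r_t,m_{\pi(t)}).$$
We have $\eta\,\mathbb E\,A=O(\mathrm{OPT})$, and Lemma 7 bounds the last expectation by $O(\mathrm{OPT})$. ∎

### 5.4 Conclusion

The reach instance does not depend on the prices drawn in Proposition 6. Apply that proposition conditionally on the tree and the instance, and then use Hölder's inequality. By Lemmas 8 and 9, the expected real cost is at most
$$O\big(\sqrt{ph}+p^5\big)\,(\mathbb E\,Z)^{1-1/p}\,\big(\log^2 n\cdot\mathbb E\,W\big)^{1/p}.$$

Take $p=2+\ln\ln n$, so that $(\log^{11}n)^{1/p}=O(1)$. By Lemmas 9 and 10, the bound becomes
$$O\big(\sqrt{ph}+p^5\big)\,\log n\log\log n\cdot\mathrm{OPT}.$$
Since $h=O(\log(2\Delta))$, Theorem 2 follows. ∎

## 6. Proof of Theorem 1

Theorem 2 gives an algorithm $\mathcal A$ with ratio $\beta=O((\log n\log\log n)^{3/2})$ whenever the aspect ratio is at most $n^2$. We remove this restriction by doubling a guess of the optimum.

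Let $\mathrm{OPT}_t$ be the optimal cost for the first $t$ requests. It is nondecreasing in $t$. Competitive guarantees also hold for prefixes: complete a prefix by placing requests at the servers that its optimum leaves unused.

**Switching between algorithms.** Suppose we follow a succession of algorithms, each simulated from the first request. Let $C_i$ be the total cost of the $i$-th algorithm up to the time we stop following it. We claim that we can serve the requests at cost at most $2\sum_iC_i$.

Maintain a bijection between simulated and real unused servers, with potential $\Psi$, as in Lemma 8. At a switch, consider the symmetric difference of the old and new simulated matchings. Its paths pair the servers used only by the old matching with those used only by the new one. The two unused sets therefore have a bijection whose total length is at most the sum of the two costs so far.

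Composing with this bijection increases $\Psi$ by at most that sum. Algorithm $i$ is thus charged its earlier cost when we switch to it, its cost while we follow it, and $C_i$ when we leave it. This proves the claim.

**The algorithm.** While $\mathrm{OPT}_t=0$, follow Permutation, which pays nothing. Afterwards, request $t$ belongs to *phase $\Lambda$*, where $\Lambda$ is the least number $2^i$, $i\in\mathbb Z$, that is at least $\mathrm{OPT}_t$. The phases depend only on the input.

For distinct $x,y\in P$, define
$$d_\Lambda(x,y)=\min\big(n\Lambda,\ \max(d(x,y),\Lambda/n)\big).$$
This is a metric of aspect ratio at most $n^2$.

In phase $\Lambda$, follow $\mathcal A$ simulated on $d_\Lambda$. If that simulation chooses an edge of $d$-length greater than $n\Lambda$, for the current request or an earlier one, follow Permutation instead for the rest of the phase, including the current request.

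**Cost.** At the end of phase $\Lambda$, the $d_\Lambda$-optimum of the prefix is at most $\Lambda+n(\Lambda/n)=2\Lambda$. So the expected $d_\Lambda$-cost of the simulation is at most $2\beta\Lambda$. Until we abandon it, its $d$-cost is at most its $d_\Lambda$-cost.

By Markov's inequality, Permutation is needed in this phase with probability at most $2\beta/n$. Its cost up to the end of the phase is at most $2n\Lambda$. The phase therefore contributes at most $6\beta\Lambda$ to $\mathbb E\sum_iC_i$.

The values $\Lambda$ are distinct powers of two below $2\,\mathrm{OPT}$, so they sum to at most $4\,\mathrm{OPT}$. The expected total cost is at most $48\beta\cdot\mathrm{OPT}$. ∎
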